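\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\theoremstyle{definition}
\newtheorem{df}[subsection]{Definition}
\newtheorem{const}[subsection]{Construction}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fn}{\mathfrak{n}}
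\newcommand{\Hint}{\mathcal{H}^{\mathrm{int}}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\defect}{def}
\DeclareMathOperator{\corank}{corank}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GSpin}{\mathrm{GSpin}}

\begin{document}
\title[Integral Hecke operators]{Integral Hecke operators on the coherent cohomology of Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Using Grothendieck-Serre duality with supports,
we prove the conjecture of Fakhruddin-Pilloni on integral Hecke operators, in all weights, for Shimura varieties of Hodge type at odd split primes.
For orthogonal Shimura varieties, we prove it at every odd prime of hyperspecial level.
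\end{abstract}
\maketitle

\section{Introduction}

Let $\fX_\Sigma$ be a toroidal compactification, with boundary $D$, of the integral model of a Shimura variety of hyperspecial level at $p$,
and let $\cV_\kappa$ be the automorphic vector bundle of weight $\kappa$.
The conjecture of Fakhruddin-Pilloni \cite[\S 4]{FP} predicts that the subring
\[
\Hint_\kappa:=\bigoplus_\lambda \Z\cdot p^{\pair{\infty(\kappa)}{\lambda}}[V_\lambda]
\]
of the spherical Hecke algebra at $p$ acts on the complexes
\begin{equation}
\label{intro.1}
R\Gamma(\fX_\Sigma,\cV_\kappa),
\qquad
R\Gamma(\fX_\Sigma,\cV_\kappa(-D)).
\end{equation}
Here $[V_\lambda]$ is the Satake basis, and $\infty(\kappa)$ is the dominant conjugate of $-\kappa-\rho$.
Such an action provides Hecke operators at $p$ on coherent cohomology modulo $p^r$ in every degree.

\

For modular forms of weight $w$, this is the integrality of $T_p=p^{-\min(1,w)}T_p^{\mathrm{naive}}$.
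For Hilbert modular varieties, Emerton-Reduzzi-Xiao \cite[Proposition 3.11]{ERX} treated a cone of weights, and Fakhruddin-Pilloni treated all weights.

\

For symplectic Shimura varieties, and for unitary ones at split places,
Fakhruddin-Pilloni used local models to construct the operators with $\lambda$ minuscule.
In the unitary case these generate $\Hint_\kappa$, but their commutativity was left open.
After inverting $p$, Boxer-Pilloni \cite{BP} proved lower bounds for the valuations of Hecke eigenvalues.

\

Two difficulties appear when $\lambda$ is not minuscule.
The Hecke correspondence has no well understood integral model.
Moreover, if $\infty(\kappa)$ is singular, then $p^{\pair{\infty(\kappa)}{\lambda}}[V_\lambda]$ is a combination of double cosets whose terms need not be integral separately.
We overcome both for split groups.

\begin{thmalpha}[See Theorem \ref{split.2}]
\label{intro.A}
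Consider a Shimura variety of Hodge type with group $G$ and hyperspecial level at an odd prime $p$.
If $G_{\Q_p}$ is split, then for every weight $\kappa$ the ring $\Hint_\kappa$ acts canonically on both complexes \eqref{intro.1}.
The action extends the usual one on the generic fiber, is independent of $\Sigma$, and commutes with the Hecke operators away from $p$.
\end{thmalpha}

Thus every Shimura variety of Hodge type satisfies the conjecture at a set of primes of positive density.
For orthogonal groups we can remove the splitting hypothesis.

\begin{thmalpha}[See Theorem \ref{orth.3}]
\label{intro.B}
Let $V$ be a quadratic space over $\Q$ of signature $(d,2)$ with $d\geq 3$.
Then the conclusion of Theorem \ref{intro.A} holds for $G=\GSpin(V)$ at every odd prime of hyperspecial level.
\end{thmalpha}

This includes the scalar weights $1,\ldots,d-1$, all of which are singular.

\

By duality, a Hecke operator is a class in the $d$-th local cohomology of $\fX_\Sigma\times\fX_\Sigma$ along the Hecke correspondence, where $d$ is the relative dimension.
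Classes with supports were used in this way for Hodge cohomology by Chatzistamatiou-R\"ulling \cite{CR}.
A depth argument shows that integrality can be tested at the generic points of the special fiber of the support, so no good model of the correspondence is needed.
For split $G$ these points are ordinary.
This density statement goes back to Faltings-Chai \cite[Chapter VII]{FC} for Siegel varieties, and in the interior we follow the dimension count of Lee \cite{Lee}.
Serre-Tate coordinates then turn the conjecture into a bound for exponential sums, which we prove in Theorem \ref{sum.1}.
For the symplectic group, related sums occur in the formulas of Hafner-Walling \cite{HW}.
Theorem \ref{intro.B} also requires an analysis of supersingular components, based on the work of Howard-Pappas \cite{HP}.

\

We do not prove the whole conjecture:
the prime $2$ and the non-split primes outside Theorem \ref{intro.B} are not covered.
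We recall announcements by Lee and Madapusi of work on $p$-isogenies with $G$-structure directed at the same conjecture.
We have not seen a written account, and we use nothing from it.

\subsection*{Notation and conventions}
The prime $p$ is odd.
We fix a Shimura datum of Hodge type of dimension $d$, a place of its reflex field above $p$, and a reductive model $G$ over $\Z_p$ of its group.
The level is $K=G(\Z_p)K^p$ with $K^p$ sufficiently small.
We assume that the Hodge cocharacter has a representative $\mu$ over $\Z_p$, which holds in both theorems.
Cocharacters are defined over $\Q_p$ unless we say otherwise.
An action on a complex is a ring homomorphism to its endomorphisms in the derived category.

\

\begin{tabular}{l|l}
$M$ & centralizer of $\mu$
\\
$P=MN$ & parabolic such that $\fn:=\operatorname{Lie}N$ gives the tangent bundle
\\
$\rho=\rho_M+\rho_N$ & half sum of the roots of a Borel subgroup of $P$
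\\
$G_0$, $M_0$, $N_0$ & groups of $\Z_p$-points
\\
$O$ & finite unramified extension of $\Z_p$ splitting $G$
\\
$k$, $\breve O$ & $\overline{\F}_p$ and its ring of Witt vectors
\\
$v$ & valuation with $v(p)=1$
\\
$L_\kappa$ & $M$-stable $O$-lattice in the representation of highest weight $\kappa$
\\
$\fX\subset \fX_\Sigma$ & integral model \cite{Kis10} over $O$ and its compactification \cite{MP19}
\\
$\cV_\kappa$ & canonical extension of the bundle attached to $L_\kappa$
\end{tabular}

\section{Duality with supports}
\label{dual}

In this section, $X$ and $Y$ are smooth projective $O$-schemes of pure relative dimension $d$, with vector bundles $\cE$ and $\cF$.
We write $p_1,p_2$ for the projections of $X\times Y$ and $\eta$ for generic fibers.
Local rings at points in characteristic $p$ are taken after base change to $\breve O$.

\begin{df}
For a closed subset $Z\subset X\times Y$, we set
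\[
\Cor_Z(\cF,\cE):=H^d_Z(X\times Y,\cE\boxtimes(\cF^\vee\otimes\omega_{Y/O}))
\]
and call its elements \emph{kernels}.
We say that $Z$ is \emph{thin} if $Z_\eta$ and $Z_k$ have dimension at most $d$.
\end{df}

By the K\"unneth formula and Serre duality, a kernel induces a morphism $R\Gamma(Y,\cF)\to R\Gamma(X,\cE)$.
Cup product followed by the trace along the middle factor gives a pairing
\[
\Cor_Z\times \Cor_{Z'}\to \Cor_{Z\circ Z'},
\]
where $Z\circ Z'$ is the set-theoretic composite.
It induces the composition of morphisms, and it commutes with inverting $p$.

An element of $\Cor_Z[1/p]$ is \emph{integral at} a point of $Z_k$ if its germ there comes from the stalk of the local cohomology sheaf $\underline{H}^d_Z$.

\begin{prop}
\label{dual.1}
Let $Z\subset Z'$ be thin.
\begin{enumerate}
\item[\textup{(i)}] The group $\Cor_Z$ has no $p$-torsion, and $\Cor_Z=\Cor_Z[1/p]\cap \Cor_{Z'}$.
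\item[\textup{(ii)}] If $c\in \Cor_Z[1/p]$ is integral at a dense set of points of $Z_k$, then $c\in \Cor_Z$.
\end{enumerate}
\end{prop}
\begin{proof}
On a regular scheme, the local cohomology of a vector bundle vanishes in degrees below the codimension of the support.
Applying this to $X\times Y$ and to its special fiber, we obtain an exact sequence of sheaves
\[
0\to \underline{H}^d_Z\xrightarrow{p}\underline{H}^d_Z\to \underline{H}^d_{Z_k},
\]
and $\Cor_Z$ is the group of global sections of the first term.
For the same reason, $\underline{H}^d_Z\to \underline{H}^d_{Z'}$ and $\underline{H}^d_{Z_k}\to \underline{H}^d_{Z'_k}$ are injective.
This proves (i).

For (ii), suppose $p^rc\in \Cor_Z$ with $r\geq 1$.
Its image in $\underline{H}^d_{Z_k}$ vanishes at the given points, so it is supported in dimension less than $d$.
Such a section is zero, again by the codimension bound.
Hence $p^{r-1}c\in \Cor_Z$, and we conclude by induction.
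\end{proof}

\begin{const}
\label{dual.2}
Suppose that $Z_\eta\to X_\eta$ is finite.
If $Z_r$ denotes the $r$-th infinitesimal neighborhood of $Z_\eta$, then duality for $p_1$ gives
\begin{equation}
\label{dual.2.1}
\Cor_Z(\cF,\cE)[1/p]\simeq \colim_r \Hom(p_{1*}(p_2^*\cF|_{Z_r}),\cE_\eta).
\end{equation}
Such a kernel is therefore determined by its restriction to a dense open subset of $X_\eta$.
By transitivity of traces, \eqref{dual.2.1} is compatible with composition.

The same duality holds over the completed local ring at a $k$-point $(x,y)$ where $Z\to X$ is quasi-finite.
Hence $c\in\Cor_Z[1/p]$ induces a continuous map with bounded denominators
\[
c_{x,y}\colon \widehat{\cF}_y\to \widehat{\cE}_x[1/p],
\]
and $c$ is integral at $(x,y)$ if and only if $c_{x,y}$ takes values in $\widehat{\cE}_x$.
\end{const}

At the other points we will use the following criterion.

\begin{lem}
\label{dual.3}
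Let $\fC$ be a normal flat $O$-scheme of relative dimension $d$, finite over an open subset $U$ of $X\times Y$, with image $Z\cap U$.
Assume that $\fC_\eta\to X_\eta$ is \'etale, and that over $U$ the kernel $c$ is given by a map $\phi\colon p_2^*\cF\to p_1^*\cE$ on $\fC_\eta$ followed by the trace.
Let $z\in U$ be a generic point of $Z_k$.
Suppose that at each point of $\fC$ above $z$ there is an integer $a$ such that $p^a\phi$ is regular and the image of $\Omega^d_{\fC/O}$ contains $p^{-a}p_1^*\omega_{X/O}$.
Then $c$ is integral at $z$.
\end{lem}
\begin{proof}
By duality for the finite morphism $\fC\to U$, the kernel $c$ is the image of the rational section $\phi\otimes 1$ of
\[
\underline{\Hom}(p_2^*\cF,p_1^*\cE)\otimes (\omega_{\fC/O}\otimes p_1^*\omega_{X/O}^{-1}).
\]
At the points above $z$, the scheme $\fC$ is regular, hence a local complete intersection over $O$.
So there is a map $\Omega^d_{\fC/O}\to\omega_{\fC/O}$ extending the identity of the generic fiber.
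Thus the section $1$ is divisible by $p^a$, and $\phi\otimes 1$ is regular.
\end{proof}

\section{Hecke correspondences are thin}
\label{thin}

The purpose of this section is to reduce the conjecture to a local question in the interior.
Fix a symplectic embedding with a lattice that is self-dual at $p$.
It gives a finite morphism $\fX\to\fA$ to a Siegel variety and an abelian scheme $A$ over $\fX$.
We use the cofinal system of smooth projective cone decompositions that refine one induced from $\fA$.
Then $\fX_\Sigma$ is a toric modification of the normalization in $\fX$ of a toroidal compactification of $\fA$.
Refining $\Sigma$ is again a toric modification, so it does not change the complexes \eqref{intro.1}.
Let $\cV$ denote either $\cV_\kappa$ or $\cV_\kappa(-D)$.

\begin{const}
\label{thin.1}
Let $\Omega$ be a finite union of double cosets of $K$ in $G(\mathbb{A}_f)$, and let $p_1,p_2\colon C\to \fX_\eta$ be the corresponding finite \'etale Hecke correspondence.
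We call $\Sigma'$ \emph{adapted} to $(\Omega,\Sigma)$ if $p_2$ extends to a morphism $\overline C\to \fX_{\Sigma,\eta}$, where $\overline C$ is the normalization of $\fX_{\Sigma',\eta}$ in $C$ via $p_1$.
Every sufficiently fine $\Sigma'$ is adapted, and then $p_2^*\cV_\kappa\simeq p_1^*\cV_\kappa$ on $\overline C$, see \cite{Har}.
Let
\[
Z_\Omega\subset \fX_{\Sigma'}\times\fX_\Sigma
\]
be the closure of the image of $C$.
For a bi-invariant $\Q$-valued function $h$ on $\Omega$, the trace of $p_1$ weighted by $h$ is a map $p_{1*}p_2^*\cV\to\cV$.
By \eqref{dual.2.1}, it is a kernel
\[
c(h)\in \Cor_{Z_\Omega}(\cV,\cV)[1/p].
\]
It induces the usual operator $(hf)(\tilde x)=\sum_{g\in \Omega/K}h(g)f(\tilde xg)$ on the generic fiber.
\end{const}

We recall the structure of the boundary from \cite[Theorem 4.1.5]{MP19} and \cite[Chapter IV]{FC}.
The completed local ring at $x\in \fX_\Sigma(k)$ is that of a smooth relative torus embedding $\Xi(\sigma)\to\fB$ at a point of its closed stratum.
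Over the interior of its spectrum, $A$ is the Mumford quotient $J/Y$ of a semi-abelian scheme by a lattice, whose periods are units times monomials in the toric coordinates.
The scheme $J$ comes from $\fB$, and $\fB$ is quasi-finite over the moduli stack of semi-abelian schemes with polarized abelian part.

A \emph{radial arc} at $x$ is a $k[[t]]$-point centered at $x$ and generically in the interior, along which $J$ is constant.
The last condition says that the image in $\fB$ is constant.
Radial arcs exist at every point.

\begin{lem}
\label{thin.2}
Let $(x,y)\in Z_\Omega(k)$, and let $\gamma$ be a radial arc at $x$.
After a finite extension of $k[[t]]$, there is a radial arc $\gamma'$ at $y$ such that $(\gamma,\gamma')$ lies in $Z_\Omega$.
\end{lem}
\begin{proof}
Choose a finite extension $O'$ of $\breve O$ and a point $c\in C(O'[1/p])$ specializing to $(x,y)$.
Then $p_1(c)$ determines an $O'$-point of $\fB$.
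Let $R$ be the completed local ring at $x$ of the fiber of $\Xi(\sigma)$ over this point.
Thus $J$ is constant over $R$, and $\gamma$ factors through $\Spec R$.
Pull back $C$ to the interior of $\Spec R[1/p]$, and let $R'$ be the normalization of $R$ in the connected component containing $c$.
It is a complete normal local ring.
Let $U'$ be the interior of $\Spec R'$.

After scaling, the Hecke quasi-isogeny is an isogeny $A\to A'$ over $U'[1/p]$.
The intersection of its kernel with the torsion of $J$ is pulled back from $O'[1/p]$, since $U'[1/p]$ is connected.
Let $J'$ be the quotient of $J$ by the flat closure of this subgroup.
It is again constant.
We have $A'=J'/Y'$, where $Y'$ contains $Y$ with finite index.
The map $Y'\to J'$ extends over $U'$, because a multiple of it does and $U'$ is normal.
By Mumford's construction \cite[Chapter III]{FC}, $A'$ extends to a semi-abelian scheme over $R'$ that is abelian over $U'$.
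Since $\fX\to\fA$ is finite, $p_2$ extends to $U'\to\fX$.

Whether this extends to a morphism to $\fX_\Sigma$ at a point of $\Spec R'$ depends only on the cone spanned by the valuations of the periods at that point.
This is \cite[Theorem IV.5.7(5)]{FC} for the Siegel variety, and it persists under normalization and toric modification.
A power of each period of $Y'$ is a unit times a monomial in the toric coordinates of $R$.
Hence the cone at the closed point equals the cone at a generic point of the deepest boundary stratum of $\Spec R'$.
The latter point has characteristic $0$, and there the extension exists because $\Sigma'$ is adapted.

We obtain $\Spec R'\to Z_\Omega$.
It sends the closed point to $(x,y)$, as we see by specializing $c$.
Lift $\gamma$ to $R'$ after a finite extension and project to the second factor.
The resulting arc is radial since $J'$ is constant.
\end{proof}

For a $\sigma$-conjugacy class $b$, let $\defect(b)$ be the $\Q_p$-rank of $G$ minus that of the $\sigma$-centralizer of $b$.

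\begin{prop}
\label{thin.3}
Let $Z$ be a composite of sets of the form $Z_\Omega$.
Then $Z_k\cap(\fX\times\fX)$ is dense in $Z_k$, and its part over the Newton stratum of $b$ has dimension at most $d-\defect(b)$.
In particular, $Z$ is thin.
Moreover, $p_1\colon Z\to \fX_{\Sigma'}$ is quasi-finite over the ordinary locus of $\fX_k$.
\end{prop}
\begin{proof}
The generic fiber of $Z$ is finite over the first factor.
Repeated use of Lemma \ref{thin.2} shows that every $k$-point of $Z$ is a specialization of an interior point of $Z_k$.

An interior $k$-point $(x,y)$ of $Z_\Omega$ lifts to $C$.
This gives a quasi-isogeny $A_x\to A_y$ of bounded denominator.
It respects the crystalline tensors, since they correspond to the \'etale tensors at any lift \cite[\S 1.3]{Kis17}.
By composition, the same holds for $Z$.
So for fixed $x$ with Newton class $b$, the Dieudonn\'e module of $A_y$ lies in a bounded part of the affine Deligne-Lusztig variety $X_\mu(b)$.
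Through the Rapoport-Zink uniformization map of $\fA$, it determines $y$ up to finitely many choices.
Hence the fiber of $Z$ over $x$ has dimension at most
\[
\dim X_\mu(b)=\pair{\rho}{\mu-\nu_b}-\tfrac12\defect(b),
\]
where $\mu$ is taken dominant and $\nu_b$ is the Newton point \cite[Theorem 3.1]{Zhu}.
This is $0$ for ordinary $b$.
The Newton stratum has dimension $\pair{\rho}{\mu+\nu_b}-\frac12\defect(b)$ by \cite{Ham}.
Add the two and use $\pair{2\rho}{\mu}=d$.
\end{proof}

We call $h$ \emph{integral} if $c(h)\in \Cor_{Z_\Omega}(\cV,\cV)$.
By Propositions \ref{dual.1} and \ref{thin.3}, this can be tested in the interior.
So it depends only on $h$ and $L_\kappa$.

\begin{prop}
\label{thin.4}
The integral functions form a ring, which contains the $\Z$-valued Hecke algebra away from $p$.
This ring acts on $R\Gamma(\fX_\Sigma,\cV)$, compatibly with refinement of $\Sigma$ and with the action on the generic fiber.
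\end{prop}
\begin{proof}
Let $h$ and $h'$ be integral, supported on $\Omega$ and $\Omega'$.
Choose $\Sigma'$ adapted to $(\Omega',\Sigma)$ and $\Sigma''$ adapted to $(\Omega,\Sigma')$.
We have
\[
c(h)\circ c(h')=c(h*h')
\]
after inverting $p$, because this holds in the interior of the generic fiber.
The set $Z_\Omega\circ Z_{\Omega'}$ is thin.
By Proposition \ref{dual.1}(i), $h*h'$ is integral and the equality holds integrally.

A correspondence away from $p$ extends to a finite \'etale one over $\fX$ that identifies the bundles, so it is integral by Construction \ref{dual.2}.
This applies to the unit element, whose kernel induces the pullback along a refinement.
Taking $h$ or $h'$ to be the unit shows that the operators are independent of all choices.
\end{proof}

\section{Exponential sums}
\label{sum}

This section is purely local.
We assume that $G$ is split with only classical simple factors, or that $G$ is a quasi-split $\GSpin$ group with $M$ the Levi subgroup of the stabilizer of an isotropic line.
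Groups of Hodge type have only classical factors, so this covers both theorems.
The group $N$ is abelian, since $\mu$ is minuscule.

For dominant $\lambda$, the function $[V_\lambda]$ on $G(\Q_p)$ has as its Satake transform the (twisted) character of highest weight $\lambda$.
We recall from \cite{Gro} and \cite[\S 3]{FP} that
\begin{equation}
\label{sum.0.1}
[V_\lambda]=p^{-\pair{\rho}{\lambda}}\Big(1_{G_0\lambda(p)G_0}+\sum_{\lambda'<\lambda}d_{\lambda\lambda'}1_{G_0\lambda'(p)G_0}\Big),
\qquad d_{\lambda\lambda'}\in\Z.
\end{equation}

For a spherical function $h$, an element $m\in M(\Q_p)$, and a smooth character $\psi\colon N(\Q_p)\to \overline{\Q}_p^\times$, we set
\[
S(h,m,\psi):=\frac{1}{\mathrm{vol}(mN_0m^{-1})}\int_{N(\Q_p)}h(nm)\psi(n)\,dn.
\]
This vanishes unless $\psi$ is trivial on $N_0$ and on $mN_0m^{-1}$.

Let $\xi$ be a rational character of the maximal torus that is antidominant for $M$ and integral on the coroots of $G$.
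Let $\infty_\xi$ be the dominant conjugate of $\rho_M-\rho_N-\xi$.
If $\xi$ is the lowest weight of $L_\kappa$, then $\infty_\xi=\infty(\kappa)$.
For $m\in M_0\nu(p)M_0$ with $\nu$ dominant for $M$, we set
\[
\xi(m):=\pair{\xi}{\nu},
\qquad
o(\nu):=\sum_{\alpha\in\fn}\max(0,\pair{\alpha}{\nu}).
\]
The set $N_0mG_0/G_0$ has $p^{o(\nu)}$ elements.

\begin{thm}
\label{sum.1}
For every dominant $\lambda$, the function $h=p^{\pair{\infty_\xi}{\lambda}}[V_\lambda]$ satisfies
\begin{equation}
\label{sum.1.1}
v(S(h,m,\psi))+\xi(m)\geq 0
\quad\text{for all $m$ and $\psi$.}
\end{equation}
\end{thm}

We first treat a sum over a finite field.
For an $\F_p$-vector space $E$, let $N(E)$ be the space of symmetric tensors in $E\otimes E$ (case $\epsilon=1$) or of alternating tensors (case $\epsilon=-1$).

\begin{lem}
\label{sum.2}
Let $\dim E=c$, and let $\psi$ be a character of $N(E)$.
There are integers $\gamma_0,\ldots,\gamma_c$ such that, for every function $F$ on the nonnegative integers,
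\[
\sum_{y\in N(E)}F(\corank y)\psi(y)=\sum_{j=0}^c\gamma_j F_{c-j},
\qquad
F_r:=\sum_{y\in N(\F_p^r)}F(\corank y).
\]
They satisfy $v(\gamma_{2s})\geq s(c-s+\epsilon)$.
If $\epsilon=-1$, then $\gamma_{2s+1}=0$.
If $\epsilon=1$, then $v(\gamma_{2s+1})\geq s(c-s)+\lfloor (c+1)/2\rfloor$.
\end{lem}
\begin{proof}
Regard $\psi$ as a symmetric or alternating form on $E$.
It is trivial on $N(E')$ exactly when $E'\subset E$ is totally isotropic.
Let $\mathrm{m}(I):=(-1)^{\dim I}p^{\binom{\dim I}{2}}$ be the M\"obius function of the lattice of subspaces.
With $u:=-p^{(1+\epsilon)/2}$, we have $|N(I)|=u^{\dim I}\mathrm{m}(I)$.
Define
\[
\chi(W):=\sum_{I\subset W\text{ totally isotropic}}\mathrm{m}(I),
\qquad
\gamma_j:=u^j\sum_{W\subset E,\ \dim W=j}\chi(W).
\]
M\"obius inversion gives, for every $E'\subset E$,
\[
\sum_{W\subset E'}u^{\dim W}\chi(W)\,|N(E'/W)|=\sum_{y\in N(E')}\psi(y).
\]
Summing over all $E'$ of codimension $i$ proves the desired formula for the Gaussian binomial coefficient $F(r)=\binom{r}{i}_p$.
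These functions span all functions on $\{0,\ldots,c\}$.

Up to sign, $\chi(W)$ is the reduced Euler characteristic of the poset of nonzero totally isotropic subspaces of $W$.
If $W$ is degenerate, this poset is contractible, as we see by adding a line of the radical.
Otherwise $\chi(W)=\pm p^{e(\dim W)}$ by the Solomon-Tits theorem, where $p^{e(\dim W)}$ is the $p$-part of the order of the isometry group $\Aut(W)$.
Explicitly, $e(r)=r^2/4$ if $\epsilon=-1$ and $e(r)=\lfloor (r-1)^2/4\rfloor$ if $\epsilon=1$.

Let $\overline E$ be the quotient of $E$ by its radical, and let $r:=\dim\overline E$.
By Witt's theorem, the number of nondegenerate subspaces of $E$ isometric to a given $W\subset\overline E$ of dimension $j$ is
\[
p^{j(c-r)}\,|\Aut(\overline E)|\,/\,(|\Aut(W)|\,|\Aut(W^\perp)|).
\]
Hence $v(\gamma_j)\geq jv(u)+j(c-r)+e(r)-e(r-j)$.
If $\epsilon=-1$, then only $j=2s$ occurs, and the right-hand side is at least $s(c-s)$.
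If $\epsilon=1$, it is at least $j+\sum_{i=1}^j\lfloor (c-i)/2\rfloor$.
This equals $s(c-s+1)$ for $j=2s$ and $s(c-s)+\lfloor (c+1)/2\rfloor$ for $j=2s+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sum.1}]
After conjugating $\psi$, we may take $m=\nu(p)$ with $\nu$ dominant for $M$.
We abbreviate $S(\nu,\psi):=S(h,\nu(p),\psi)$.

Step 1. \emph{The trivial character.}
By transitivity of the Satake transform, $S([V_\lambda],m,1)$ is $p^{\pair{\rho_N}{\nu}}$ times an integral combination of the values $[V^M_{\nu'}](m)$.
Here $\nu'$ runs over the $M$-dominant weights of $V_\lambda$.
By \eqref{sum.0.1} for $M$, such a value has valuation at least $-\pair{\rho_M}{\nu'}$, and it vanishes unless $\nu\leq\nu'$ for $M$.
In that case $\pair{\rho_N}{\nu}=\pair{\rho_N}{\nu'}$ and $\pair{\xi}{\nu}\geq\pair{\xi}{\nu'}$.
So \eqref{sum.1.1} for $\psi=1$ follows from
\[
\pair{\rho_M-\rho_N-\xi}{\nu'}\leq\pair{\infty_\xi}{\lambda}.
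\]

Step 2. \emph{Reduction to generators.}
The Iwasawa decomposition gives
\[
S(h*h',m,\psi)=\sum_{m_1\in M(\Q_p)/M_0}S(h,m_1,\psi)\,S(h',m_1^{-1}m,\psi\circ\Ad(m_1)).
\]
We also have $\xi(m_1m_2)\geq\xi(m_1)+\xi(m_2)$, since $\xi$ is antidominant.
Hence the functions satisfying \eqref{sum.1.1} form a $\overline{\Z}_p$-algebra.
The product $[V_\lambda]*[V_{\lambda'}]$ is $[V_{\lambda+\lambda'}]$ plus an integral combination of lower terms, and $\infty_\xi$ is dominant.
It therefore suffices to treat generators of the monoid of dominant cocharacters.

The assertion for $\lambda$ is equivalent to the assertion for its image in $G^{\mathrm{ad}}$.
Indeed, the supports of $[V_\lambda]$ in the two affine Grassmannians are identified, and adding a rational character of $G$ to $\xi$ does not change the left-hand side of \eqref{sum.1.1}.
The sums are multiplicative in products.
So we may assume that $G$ is adjoint and simple, that $N\neq 1$, and that $\lambda$ is a generator.

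We may also assume that $\psi$ is trivial on $N_0$ and $mN_0m^{-1}$.
If the support of $h$ meets $N(\Q_p)mG_0$ only within $N_0mG_0$, then $S(\nu,\psi)=S(\nu,1)$ and Step 1 applies.
By the Bruhat decomposition, this is always so for minuscule $\lambda$.
In particular, type $A$ is settled.

The remaining generators have the form $\lambda=(1^i,0,\ldots,0)$ in a group $\Sp(\Lambda)$ or $\SO(\Lambda)$ with $\Lambda$ self-dual, and we compute in that group.
For an orthogonal group of rank $l$ in even dimension, we have $i\leq l-2$ in the split case and $i\leq l-1$ in the non-split case.
The function $h$ is supported on the $g$ with $g\Lambda\subset p^{-1}\Lambda$.
It depends only on the \emph{type} $\dim_{\F_p}(g\Lambda+\Lambda)/\Lambda$.
Let $h_j$ be its value on type $j$, so that $h_j=0$ for $j>i$.
Up to an automorphism of $G$, there are two possibilities for $P$.

Step 3. \emph{The stabilizer of an isotropic line in an orthogonal group.}
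Write $\Lambda=\Z_pe\oplus\Lambda'\oplus\Z_pf$, and let $\delta$ be the rank of $\Lambda'$.
The elements $n_x\in N(\Q_p)$ are indexed by $x\in\Lambda'[1/p]$.
They fix $e$, send $w\in\Lambda'$ to $w-(w,x)e$, and send $f$ to $f+x-Q(x)e$.
Let $m$ act on $e$ by $p^a$.
If $h(n_xm)\neq 0$, then $\nu=(a;1^j,0,\ldots,0)$ with $|a|\leq 1$, and
\[
x\in p^{a-1}\Lambda'\cap p^{-1}m\Lambda',
\qquad
Q(x)\in p^{a-1}\Z_p.
\]
For $a=1$ this forces $n_x\in N_0$, and for $a=-1$ it forces $n_x\in mN_0m^{-1}$.
So we may assume $a=0$.

Let $\Lambda_0\subset\Lambda'$ be the weight $0$ part for $\nu$, of rank $r=\delta-2j$.
Modulo $\Lambda'+m\Lambda'$, we have $x=y/p$ with $y\in\Lambda_0/p$ and $Q(y)=0$.
The type of $n_xm$ is $j$ if $y=0$ and $j+2$ otherwise.
Since $o(\nu)=j$, we obtain
\[
S(\nu,\psi)-S(\nu,1)=p^jh_{j+2}\sum_{Q(y)=0}(\psi(y)-1).
\]
We may assume that this is nonzero, so that $r\geq 2$ and $j+2\leq i$.

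Write $\psi(y)=\theta((y,w))$ with $\theta$ a nontrivial character of $\F_p$.
Completing the square gives
\[
\sum_{Q(y)=0}\psi(y)=p^{r-1}1_{w=0}+p^{-1}\sum_{t\neq 0}\theta(-Q(w)/t)\sum_y\theta(tQ(y)).
\]
For odd $r$, the second term is $0$ or $\pm p^{(r-1)/2}$.
For even $r$, it is $\pm p^{r/2-1}(p\cdot 1_{Q(w)=0}-1)$ with a sign independent of $w$.
In both cases,
\begin{equation}
\label{sum.1.2}
v(S(\nu,\psi)-S(\nu,1))\geq v(h_{j+2})+\lfloor\delta/2\rfloor.
\end{equation}

Consider $\nu_\pm:=(\pm 1;1^{j+1},0,\ldots,0)$.
We have $S(\nu_\pm,1)=p^{o(\nu_\pm)}h_{j+2}$, where $o(\nu_+)=\delta$ and $o(\nu_-)=0$.
Step 1 gives
\[
v(h_{j+2})+\pair{\xi}{\nu}+D_\pm\geq 0,
\qquad
D_\pm:=o(\nu_\pm)+\pair{\xi}{\nu_\pm-\nu}.
\]
The $D_\pm$ are integers, because $\nu_\pm-\nu$ is a coroot.
By the bound on $i$, the cocharacter $\nu_++\nu_--2\nu$ is a sum of positive coroots of $M$.
Hence $D_++D_-\leq\delta$, and one of the $D_\pm$ is at most $\lfloor\delta/2\rfloor$.
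Together with \eqref{sum.1.2} and Step 1, this proves \eqref{sum.1.1}.

Step 4. \emph{The stabilizer of a Lagrangian.}
Here $M=\mathrm{GL}_l$, and $N$ consists of the symmetric ($\epsilon=1$) or alternating ($\epsilon=-1$) matrices $x$.
If $h(n_xm)\neq 0$, then $\nu=(1^a,0^c,(-1)^b)$ and $v(x_{st})\geq\max(\nu_s,\nu_t)-1$.
The subgroup $N_0\cdot mN_0m^{-1}$ is given by $v(x_{st})\geq\min(0,\nu_s+\nu_t)$.
Modulo this subgroup, $x=y/p$ with $y\in N(\F_p^c)$ in the middle block, and $n_xm$ has type $l-\corank y$.
Lemma \ref{sum.2} with $F(r)=h_{l-r}$ gives
\[
S(\nu,\psi)=p^{o(\nu)}\sum_j\gamma_jF_{c-j}.
\]

For $s+t\leq c$, let $\nu_{s,t}:=(1^{a+s},0^{c-s-t},(-1)^{b+t})$.
Then $S(\nu_{s,t},1)=p^{o(\nu_{s,t})}F_{c-s-t}$.
By Step 1, it suffices to find, for each $j$ with $\gamma_j\neq 0$, a decomposition $j=s+t$ such that
\[
v(\gamma_j)\geq D_{s,t}:=o(\nu_{s,t})-o(\nu)+\pair{\xi}{\nu_{s,t}-\nu}.
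\]
From $o(\nu)=a(a+c+\epsilon)$ we get
\[
o(\nu_{s,t})-o(\nu)=a(s-t)+s(c-t+\epsilon).
\]
Since $\nu_{s,s}-\nu$ is a sum of positive coroots of $M$, we have $D_{s,s}\leq s(c-s+\epsilon)$.
This settles even $j$.

Odd $j=2s+1$ occurs only for $\Sp_{2l}$.
Then $\nu_{s,t}-\nu$ lies in the coroot lattice, so $D_{s,t}$ is an integer.
Since $\nu_{s+1,s}+\nu_{s,s+1}-2\nu$ is a sum of positive coroots of $M$, we have
\[
D_{s+1,s}+D_{s,s+1}\leq 2s(c-s)+c+1.
\]
So one of the two is at most $s(c-s)+\lfloor (c+1)/2\rfloor$, as required.
\end{proof}

\section{Split primes}
\label{split}

We retain the assumption on $G$ from \S \ref{sum}, and we regard functions on $G(\Q_p)$ as adelic Hecke operators.

We first recall Serre-Tate theory.
Let $H=H_1\oplus H_0$ be the symplectic $\Z_p$-lattice, graded by $\mu$ so that $\fn\subset\Hom(H_0,H_1)$.
Since $\mu$ is defined over $\Z_p$, the open Newton stratum is the ordinary locus.
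A \emph{frame} at an ordinary point $x\in\fX(k)$ is a tensor-preserving isomorphism
\[
A_x[p^\infty]\simeq (H_1\otimes\mu_{p^\infty})\oplus(H_0\otimes\Q_p/\Z_p).
\]
Frames form a torsor under $M_0$.
By \cite{Noo} and \cite{SZ}, a frame identifies the completion of $\fX$ at $x$ with the subtorus $\fn\otimes\widehat{\G}_m$ of the Serre-Tate torus.
It also trivializes the multiplicative and \'etale parts of the universal deformation, hence the graded de Rham homology.
This trivialization respects the tensors by the Hodge-Tate comparison \cite[\S 2.3]{CS}.
So it gives
\[
\widehat{\cV}_{\kappa,x}\simeq L_\kappa\otimes\widehat{\cO}_{\fX,x}.
\]

\begin{prop}
\label{split.1}
For $h\in\Hint_\kappa$, the kernel $c(h)$ is integral at every point $(x,y)\in Z_\Omega(k)$ with $x\in\fX(k)$ ordinary.
\end{prop}
\begin{proof}
We use Construction \ref{dual.2}.
Fix frames at $x$ and $y$.
Let $\widetilde{\G}_m:=\lim_p\widehat{\G}_m(\cO_{\mathbb{C}_p})$, which is a $\Q_p$-vector space, and fix a generator $\zeta$ of $\Z_p(1)\subset\widetilde{\G}_m$.

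Let $q$ be a point of $\fn\otimes\widehat{\G}_m$, and let $\tilde q\in\fn\otimes\widetilde{\G}_m$ be a lift.
The universal cover of $A_q[p^\infty]$ is $(H_1\otimes\widetilde{\G}_m)\oplus H_0[1/p]$, and the Tate module is the image of $H$ under
\[
\alpha_{\tilde q}(w_1,w_0):=(\zeta^{w_1}\tilde q(w_0),w_0).
\]
The trivialization $\alpha_{\tilde q}$ respects the \'etale tensors.
Indeed, this holds for the canonical lift, and the tower of roots of $q$ consists of connected spaces.

Identify $N$ with $\fn$.
For $nm\in P(\Q_p)$, we have
\[
\alpha_{\tilde q}\circ nm=m\circ\alpha_{\tilde q'},
\qquad
\tilde q':=\Ad(m)^{-1}(\zeta^n\tilde q).
\]
So the Hecke translate of $(A_q,\alpha_{\tilde q})$ by $nm$ has Serre-Tate parameter the image of $\tilde q'$.
Its reduction is obtained, with its frame, from $A_x$ by the quasi-isogeny $m$.
As a point $x_m\in\fX(k)$, it depends only on $mM_0$, since a point is determined by its image in $\fA$ and its crystalline tensors \cite[Corollary 1.3.11]{Kis17}.
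In the two frames, the Hecke isomorphism $p_2^*\cV_\kappa\to p_1^*\cV_\kappa$ is the action of $m$ on $L_\kappa[1/p]$.

Let $\ell\in L_\kappa$ and $\chi\in\Hom(\fn,\Z_p)$.
Put $\chi_m:=\chi\circ\Ad(m)^{-1}$, and let $\psi_m(n)\in\mu_{p^\infty}$ be the image of $\zeta^{\chi_m(n)}$.
The Iwasawa decomposition gives
\[
c(h)_{x,y}(\ell\otimes q^\chi)=\sum_{mM_0,\ x_m=y}S(h,m,\psi_m)\;m\ell\otimes q^{\chi_m},
\]
where the representatives $m$ are chosen to induce the given frame at $y$.
A term vanishes unless $\psi_m$ is trivial on $N_0$, and then $q^{\chi_m}\in\widehat{\cO}_{\fX,x}$.
If $\xi$ is the lowest weight of $L_\kappa$, then $m\ell\in p^{\xi(m)}L_\kappa$.
Hence every term is integral by Theorem \ref{sum.1}.
The elements $\ell\otimes q^\chi$ span a dense submodule of $\widehat{\cV}_{\kappa,y}$, so we are done.
\end{proof}

\begin{thm}
\label{split.2}
Assume that $G$ is split.
Then every element of $\Hint_\kappa$ is integral.
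In particular, Theorem \ref{intro.A} holds.
\end{thm}
\begin{proof}
Suppose that $b$ occurs in $\fX_k$ and $\defect(b)=0$.
Since $G$ is split, $b$ is represented by $\tau(p)$ for a dominant cocharacter $\tau\leq\mu$.
Since $\mu$ is minuscule, $\tau=\mu$ and $b$ is ordinary.

The set $Z_\Omega$ is flat over $O$, so its special fiber has pure dimension $d$.
By Proposition \ref{thin.3}, the ordinary interior points are dense in it.
Now apply Propositions \ref{split.1}, \ref{dual.1}(ii), and \ref{thin.4}.
\end{proof}

\section{Orthogonal Shimura varieties}
\label{orth}

Let $G=\GSpin(V)$ be as in Theorem \ref{intro.B}.
After scaling the quadratic form, $G_0$ is the group attached to a self-dual lattice.
By Theorem \ref{split.2}, we may assume that $G$ is not split.
Then $\dim V=2l$ and $d=2l-2$.
The new feature is that $Z_{\Omega,k}$ can have supersingular components.

We recall the description of the supersingular locus from \cite[\S\S 5--7]{HP}.
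Let $\Phi$ be the Frobenius of the basic isocrystal attached to $V$.
The crystalline realization of $V$ at a point of the Rapoport-Zink space is a self-dual lattice $L$ in this isocrystal, and the Hodge line is the image of $p\Phi^{-1}L$ in $L/pL$.
The supersingular locus is covered by finitely many irreducible varieties $S_\Lambda^\pm$ of dimension $l-1$.
Here $\Lambda$ is a $\Phi$-stable lattice with $\Lambda^\vee=p\Lambda$.
The union $S_\Lambda^+\sqcup S_\Lambda^-$ parametrizes the $L$ between $p\Lambda$ and $\Lambda$ such that the Lagrangian $\cL:=L/p\Lambda\subset\Lambda/p\Lambda$ meets $\Phi\cL$ in a hyperplane.
Frobenius interchanges the two components.

The intersection of all $\cL\in S_\Lambda^\pm$ is zero, because it is stable under the special orthogonal group of $(\Lambda/p\Lambda)^\Phi$, which acts irreducibly.
Since there are finitely many $\Phi$-stable subspaces, a general $\cL$ contains no nonzero one.

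\begin{lem}
\label{orth.1}
Suppose that $pL'\subset L$ for a dense set of pairs $(L,L')\in S_\Lambda^\pm\times S_{\Lambda'}^\pm$, with independent signs.
Then $\Lambda=\Lambda'$.
For a general pair, either $\cL\cap\cL'=0$, or $\cL\cap\cL'$ is a line contained in neither $\Phi^{-1}\cL$ nor $\Phi^{-1}\cL'$.
\end{lem}
\begin{proof}
The condition is closed, so it holds for all pairs.
The intersection of all $L$ is $p\Lambda$, and dually the sum of all $L'$ is $\Lambda'$.
Hence $\Lambda'\subset\Lambda$, and equality follows by duality.

Take $(\cL,\cL')$ to be the geometric generic point, and set $I_{a,b}:=\Phi^a\cL\cap\Phi^b\cL'$.
Each pair $(\Phi^a\cL,\Phi^b\cL')$ is again generic in a product of two components, and $I_{a+1,b+1}=\Phi I_{a,b}$.
So $\dim I_{a,b}$ depends only on the parity of $a+b$.
If two Lagrangians share a hyperplane, then one of their intersections with a third Lagrangian is a hyperplane in the other.
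Accordingly, we call $I_{a,b}$ large or small.

Suppose that $I_{a,b}$ is large.
It is nonzero, so it is not $\Phi$-stable and differs from $I_{a+1,b+1}$.
Both spaces contain $I_{a+1,b}$ and $I_{a,b+1}$ as hyperplanes.
Hence
\[
I_{a+1,b}=I_{a,b+1}=I_{a-1,b+2}=\cdots.
\]
This space lies in $\bigcap_{a'\leq a+1}\Phi^{a'}\cL$, which is $\Phi$-stable and therefore zero.
So the small spaces vanish and the large ones are lines.
If $I_{0,0}$ is large, then $I_{-1,0}=I_{0,-1}=0$, which gives the last assertion.
\end{proof}

Let $\lambda$ be a dominant cocharacter of $G$ with image $(1^j,0,\ldots,0)$ in $\SO(V)$, where $0\leq j\leq l-1$.
Let $\fC_\lambda$ be the normalization of $\fX\times\fX$ in the Hecke correspondence of $G_0\lambda(p)G_0$.

\begin{prop}
\label{orth.2}
Let $R$ be the strict henselization of $\fC_\lambda$ at a supersingular generic point of its special fiber.
Then $j=l-1$.
Moreover, the Hecke isomorphism between the two $M$-torsors over $R[1/p]$ lies in $M(R)\nu(p)M(R)$, where $\nu$ is an $M$-dominant conjugate of $\lambda$ under the absolute Weyl group.
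\end{prop}
\begin{proof}
Let $L_1,L_2$ be the pullbacks along $p_1,p_2$ of the de Rham realization of $V$, and let $g\colon L_2[1/p]\to L_1[1/p]$ be the Hecke isometry.
In the \'etale realization, the maps
\begin{equation}
\label{orth.2.1}
pg,\qquad pg^{-1},\qquad p^j\textstyle\bigwedge^ig\quad(i\geq 0)
\end{equation}
preserve the lattices.
At a point of $\fC_\lambda$ with values in a finite extension of $\breve O$, Kisin's tensor functor recovers the de Rham and crystalline lattices from the \'etale one, compatibly with their common reduction to $k$, see \cite[\S\S 1.2--1.4]{Kis10} and \cite[\S 1.1]{Kis17}.
So the maps \eqref{orth.2.1} preserve these lattices too.
By normality, they are regular on $\fC_\lambda$.

The component under consideration has dimension $d=2(l-1)$ and is finite over $\fX_k\times\fX_k$.
Its $k$-points give pairs $(L,L')$ with $pL'\subset L$, lying in finitely many products $S_\Lambda^\pm\times S_{\Lambda'}^\pm$.
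By dimension, its general point gives a general pair as in Lemma \ref{orth.1}.
Hence the reduction of $pg$ modulo the maximal ideal of $R$ has rank $l-\dim(\cL\cap\cL')\geq l-1$.

Let $a_1\geq\cdots\geq a_l\geq 0$ be such that the elementary divisors of $g$ over $R$ have valuations $\pm a_i$.
By \eqref{orth.2.1}, we have $a_1\leq 1$ and $\sum a_i\leq j\leq l-1$.
We have just seen that $a_{l-1}=1$.
So $j=l-1$, $a_l=0$, and $\cL\cap\cL'$ is a line.
Identifying the generic fibers by $g$, we can write
\[
L_1=E\oplus B\oplus E^*,
\qquad
L_2=pE\oplus B\oplus p^{-1}E^*,
\]
where $E,E^*$ are dual isotropic summands and $B$ is their orthogonal complement.

At a general $k$-point, the Hodge line of $L/pL$ and the image of $pL'$ both lie in the isotropic subspace $p\Lambda/pL\simeq(\Lambda/p\Lambda)/\cL$.
There they are the images of $\Phi^{-1}\cL$ and $\cL'$.
The first is not contained in the second, since $\cL\cap\cL'\not\subset\Phi^{-1}\cL$.
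Thus a generator $e_1$ of the Hodge line of $L_1$ reduces to an element of $B\oplus E^*$ outside $E^*$.
In other words, its $B$-component is primitive.
By symmetry, the same holds for a generator $e_2$ of the Hodge line of $L_2$.
Since $e_1$ and $e_2$ are proportional, they differ by a unit.

Choose $b\in B$ such that $(e_1,b)$ is a unit.
Then $e_1$ and $b$ span a hyperbolic plane that is an orthogonal summand of both $L_1$ and $L_2$.
Its two complements are the middle graded pieces of the Hodge filtrations.
So the relative position of the $M$-torsors has image $(0;1,\ldots,1,\pm 1)$ in $\SO(V)$, which is conjugate to the image of $\lambda$.
Its spinor similitude is that of $\lambda$, as both are read off from the polarizations.
This proves the claim.
\end{proof}

\begin{thm}
\label{orth.3}
Every element of $\Hint_\kappa$ is integral.
In particular, Theorem \ref{intro.B} holds.
\end{thm}
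\begin{proof}
The cocharacters $\lambda$ considered above generate the monoid of dominant cocharacters.
By Proposition \ref{thin.4}, it suffices to treat $h=p^{\pair{\infty(\kappa)}{\lambda}}[V_\lambda]$ for such $\lambda$.
Every dominant $\lambda'<\lambda$ has the same form, with smaller $j$.

If $b$ is neither ordinary nor basic, then the isocrystal attached to $V$ has a simple summand of slope $1/r$ with $r\geq 2$, and $\defect(b)=r-1>0$.
By Proposition \ref{thin.3}, every generic point $z$ of $Z_{\Omega,k}$ is interior and either ordinary or supersingular.
The ordinary components are covered by Proposition \ref{split.1}.

Suppose that $z$ is supersingular.
By Proposition \ref{orth.2}, only the double coset of $\lambda$ passes through $z$.
Its coefficient in $h$ is $p^{\pair{\infty(\kappa)-\rho}{\lambda}}$ by \eqref{sum.0.1}.
Consider a point of $\fC_\lambda$ above $z$, with $\nu$ as in Proposition \ref{orth.2}.
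If $\xi$ is the lowest weight of $L_\kappa$, then the Hecke isomorphism maps $p_2^*\cV_\kappa$ into $p^{\pair{\xi}{\nu}}p_1^*\cV_\kappa$.

The Kodaira-Spencer isomorphism identifies $\Omega^1_{\fX/O}$ with the bundle attached to $\fn^\vee$ \cite[\S 4]{MP16}, and it is Hecke equivariant on the generic fiber.
So the elementary divisors of $p_2^*\Omega^1_{\fX/O}$ relative to $p_1^*\Omega^1_{\fX/O}$ are the $p^{-\pair{\alpha}{\nu}}$ for the roots $\alpha$ in $\fn$.
Both lattices lie in the image of $\Omega^1_{\fC_\lambda/O}$.
Hence the image of $\Omega^d_{\fC_\lambda/O}$ contains $p^{-o(\nu)}p_1^*\omega_{\fX/O}$.

Since $\nu$ is an $M$-dominant conjugate of $\lambda$, we have $o(\nu)=\pair{\rho}{\lambda}+\pair{\rho_N-\rho_M}{\nu}$.
Therefore
\[
\pair{\infty(\kappa)-\rho}{\lambda}+\pair{\xi}{\nu}+o(\nu)
=\pair{\infty(\kappa)}{\lambda}-\pair{\rho_M-\rho_N-\xi}{\nu}\geq 0.
\]
By Lemma \ref{dual.3} with $a=o(\nu)$, the kernel $c(h)$ is integral at $z$.
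We conclude by Propositions \ref{dual.1}(ii) and \ref{thin.4}.
\end{proof}

\end{document}
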